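\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\RH}{\R H^0(\X,\mathcal{E}\otimes\mathcal{L}^d)}
\newcommand{\Norm}[1]{\left\lVert #1\right\rVert}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

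\title{Topology of random real algebraic submanifolds:\\ congruences and Local Limit Theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We estimate the probability that a random real algebraic submanifold of large degree has exactly a prescribed number of connected components. In the complex Fubini--Study model, on any real projective manifold, this number obeys a Gaussian Local Limit Theorem, with the possible exception of curves of codimension at least two. For random surfaces, the same holds jointly for all the Betti numbers. In every dimension and codimension, we find the order of the covariance matrix and of the largest atom of the vector of Betti numbers, and we prove that this vector equidistributes modulo every integer, subject only to Poincar\'e duality and to the parity of the Euler characteristic. The main step is a Gaussian upper bound, valid at all frequencies, for the characteristic function of any additive topological invariant.
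\end{abstract}

\begin{description}
\item[Keywords:] Kostlan polynomials, Betti numbers, Local Limit Theorem, Bargmann--Fock field.
\item[Mathematics Subject Classification 2020:] 14P25, 60D05, 60F05, 60G15, 60G60.
\end{description}

\section{Introduction}

\paragraph{Kostlan curves.}
Let $P=\sum_{|\alpha|=d}a_\alpha\sqrt{\binom{d}{\alpha}}X^\alpha$ be a form of degree $d$ in three variables, where the $a_\alpha$ are independent standard Gaussian variables. Its zero set in $\R P^2$ is a union of circles, whose number $b_0$ is typically of order $d$. Given an integer $b$, what is the probability that $b_0=b$? Is $b_0$ even half of the time? Neither a Law of Large Numbers nor a Central Limit Theorem answers these questions. We show that the variance $V_d$ of $b_0$ is asymptotic to a positive multiple of $d$ and that, uniformly in $b\in\Z$:
\begin{equation*}
\P(b_0=b)=\frac{1}{\sqrt{2\pi V_d}}\exp\left(-\frac{(b-\E b_0)^2}{2V_d}\right)+o(d^{-\frac12}).
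\end{equation*}
Moreover, $b_0$ equidistributes modulo any fixed integer, with an error smaller than any power of $d^{-1}$. Our results are not specific to plane curves, and we now describe their natural setting.

\paragraph{Framework and background.}
Let $\X$ be a complex projective manifold of dimension $n\geq2$, with a real structure whose real locus $M$ is non-empty. Let $\mathcal{L}$ be a real Hermitian holomorphic line bundle of positive curvature, and let $\mathcal{E}$ be a real Hermitian holomorphic vector bundle of rank $r\in\{1,\dots,n-1\}$. These data define a K\"ahler metric on $\X$ and an $L^2$-inner product on the space $\RH$ of real holomorphic sections. Let $s_d$ be a standard Gaussian vector in this space and let $Z_d$ be its zero set in $M$. For $d$ large, $Z_d$ is almost surely a closed submanifold. The case $\X=\mathbb{C}P^n$, with $\mathcal{L}=\mathcal{O}(1)$ and $\mathcal{E}$ trivial, is that of $r$ independent Kostlan polynomials. Throughout the paper we set
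\begin{equation*}
m=n-r=\dim Z_d\qquad\text{and}\qquad N=d^{\frac n2},
\end{equation*}
and $b_i$ denotes the $i$-th Betti number with coefficients in $\Z/2\Z$.

Gayet and Welschinger~\cite{GW} proved that $\E b_i(Z_d)$ is of order $N$ for $0\leq i\leq m$. For hypersurfaces, Nazarov and Sodin~\cite{NS16} proved a Law of Large Numbers for $b_0$. They later obtained a lower bound for its variance on the $2$-sphere, by a small positive power of the degree~\cite{NS20}. Beliaev, McAuley and Muirhead~\cite{BMM} proved a Central Limit Theorem, with variance of volume order, for the number of components of a level set in a large cube of $\R^n$. Their result covers a class of scalar stationary fields that includes the local scaling limit of $s_d$ when $r=1$. We know of no earlier result giving the asymptotics of the individual probabilities $\P(b_0(Z_d)=b)$ in the central range.

\paragraph{Main results.}
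We begin with the number of connected components.

\begin{thm}[Local Limit Theorem]\label{thm b0}
Assume that $m\geq2$ or that $n=2$. There exists $\sigma>0$, depending only on $(n,r)$, such that $V_d=\Var(b_0(Z_d))$ satisfies $V_d=\sigma^2\Vol(M)N+o(N)$. Moreover,
\begin{equation*}
\sup_{b\in\Z}\left|\sqrt{2\pi V_d}\;\P\big(b_0(Z_d)=b\big)-\exp\left(-\frac{(b-\E b_0(Z_d))^2}{2V_d}\right)\right|\xrightarrow[d\to+\infty]{}0.
\end{equation*}
\end{thm}

Zero sets of transverse sections of a given bundle are cobordant. Hence, for each $d$, the parity of the Euler characteristic $\chi(Z_d)$ is deterministic. We denote by $\gamma_V$ the density of the centered Gaussian distribution with covariance matrix $V$.

\begin{thm}[Joint Local Limit Theorem]\label{thm joint}
Assume that $m$ is even. Let $X_d=(b_0(Z_d),\chi(Z_d))$ and let $NV'_d$ be its covariance matrix. For $d$ large, the eigenvalues of $V'_d$ lie in a fixed compact subset of $(0,+\infty)$. Uniformly over the $b\in\Z^2$ whose second coordinate has the parity of $\chi(Z_d)$, we have:
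\begin{equation*}
N\,\P(X_d=b)=2\gamma_{V'_d}\left(\frac{b-\E X_d}{\sqrt N}\right)+o(1).
\end{equation*}
\end{thm}

When $Z_d$ is a surface, $b_2=b_0$ and $b_1=2b_0-\chi$, so Theorem~\ref{thm joint} describes all its Betti numbers. In general, by Poincar\'e duality, they are encoded by the vector $\beta_d=(b_i(Z_d))_{0\leq i\leq m/2}\in\Z^k$, where $k=\lfloor m/2\rfloor+1$. Let $\Lambda=\Z^k$ if $m$ is odd and $\Lambda=\Z^{k-1}\times2\Z$ if $m$ is even. In the second case $b_{m/2}\equiv\chi$ modulo $2$. Thus $\beta_d$ belongs almost surely to a deterministic coset $\Lambda_d$ of $\Lambda$.

\begin{thm}[Betti numbers]\label{thm betti}
For any $n$ and $r$, there exist $c,C>0$ such that, for $d$ large, the eigenvalues of the covariance matrix of $\beta_d$ lie in $[cN,CN]$ and
\begin{equation*}
cN^{-\frac k2}\leq\max_{b\in\Z^k}\P(\beta_d=b)\leq CN^{-\frac k2}.
\end{equation*}
Every subsequential limit in distribution of $N^{-\frac12}(\beta_d-\E\beta_d)$ has a smooth density $\gamma$. Along the corresponding subsequence, uniformly in $b\in\Lambda_d$, we have:
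\begin{equation*}
N^{\frac k2}\P(\beta_d=b)=[\Z^k:\Lambda]\;\gamma\left(\frac{b-\E\beta_d}{\sqrt N}\right)+o(1).
\end{equation*}
\end{thm}

\begin{cor}[Congruences]\label{cor congruences}
Let $q\geq2$ be an integer and let $A>0$. For any $n$ and $r$, the following random variables are uniformly distributed, up to an error $O(d^{-A})$:
\begin{itemize}
\item the class of $\beta_d$ in $\Lambda_d/q\Lambda$, and in particular that of $b_0(Z_d)$ in $\Z/q\Z$;
\item the class in $(\Z/q\Z)^l$ of the vector counting the components of $Z_d$ diffeomorphic to $\Sigma_1,\dots,\Sigma_l$, for any pairwise non-diffeomorphic closed connected hypersurfaces $\Sigma_i\subset\R^{m+1}$.
\end{itemize}
\end{cor}

All these statements rely on one estimate, whose formulation requires a definition. Let $B_a$ be the open ball of radius $a$ centered at $0$ in $\R^n$, and let $e=(1,0,\dots,0)\in\R^r$. We write $Z(\phi)$ for the zero set of a map or section $\phi$, and we call $\phi$ \emph{regular} if it vanishes transversally.

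\begin{dfn}[Additive invariants and models]
An \emph{additive invariant} is a map $I$ from the diffeomorphism classes of closed $m$-manifolds to some $\Z^k$, such that $I(\Sigma\sqcup\Sigma')=I(\Sigma)+I(\Sigma')$. A \emph{model} is a manifold $Z(e+\psi)$, where $\psi\in\mathcal{C}^\infty_c(B_1,\R^r)$ and $e+\psi$ is regular. The values of $I$ on the models generate a subgroup $\Lambda_I$ of $\Z^k$. For any subgroup $\Gamma$ of $\Z^k$, we set $\Gamma^*=\{t\in\R^k\mid\langle t,\Gamma\rangle\subset2\pi\Z\}$.
\end{dfn}

\begin{thm}[Decay of the characteristic function]\label{thm main}
For any $n$ and $r$ and any additive invariant $I$, there exists $c>0$ such that, for all $A>0$, uniformly in $t\in\R^k$:
\begin{equation*}
\left|\E\exp\big(\mathrm{i}\langle t,I(Z_d)\rangle\big)\right|\leq\exp\left(-cN\dist(t,\Lambda_I^*)^2\right)+O(N^{-A}).
\end{equation*}
\end{thm}

\paragraph{About the proofs.}
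We show that, conditionally on suitable information, $I(Z_d)$ is a constant plus a sum of order $N$ independent terms. Each term records the presence or absence of a small copy of a model. Upgrading a Central Limit Theorem by extracting such a Bernoulli part is an idea of Davis and McDonald~\cite{DM}, developed in stochastic geometry by Penrose and Peres~\cite{PP}.

The difficulty here is that sections are analytic. A perturbation creating a small component has a tail on the whole of $M$. Many simultaneous perturbations will change the topology at unintended places, and a single such change spoils a congruence. We therefore reveal some of the Bernoulli variables, following a stopping rule, until those that remain cannot affect the topology outside their own balls. We then check that a positive proportion of them is never revealed.

For the Gaussian limit, we prove that the large components contribute little to the variance. The small ones are handled by the method of moments, grouping indices into clusters as Ancona and Letendre~\cite{AL} do for real roots.

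\paragraph{Remaining cases.}
We do not prove that the density $\gamma$ of Theorem~\ref{thm betti} is Gaussian when $m\geq3$, or when $m=1$ and $n\geq3$. In these cases we cannot exclude that the effect of a local surgery on some Betti number depends on remote parts of $Z_d$.

\paragraph{Other related works.}
For the volume of Gaussian zero sets and for numbers of critical points, which are accessible through Kac--Rice formulas, cumulant asymptotics and Central Limit Theorems are proved in~\cite{AGLS}. The limiting proportions of the topological types of nodal components were studied by Sarnak and Wigman~\cite{SW}.

\paragraph{Organization of the paper.}
Section~\ref{sec framework} gathers the preliminary estimates. Theorem~\ref{thm main} is proved in Section~\ref{sec main}. Section~\ref{sec clt} establishes the Central Limit Theorem for $(b_0,\chi)$. The other results stated above are deduced in Section~\ref{sec corollaries}.

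\section{Framework and background}\label{sec framework}

From now on $d$ is large and we write $s=s_d$. The constants $c,C>0$ may change from line to line. They may depend on the order of a moment or of a derivative, but never on $d$ or on the points under consideration. We write $\Norm{\cdot}_p$ for the norm of $L^p(\P)$, with $p\geq2$.

\subsection{Geometric setting}

Let $g$ be the metric associated with the K\"ahler form $\frac{1}{2\mathrm{i}}\partial\bar\partial\ln|\zeta|^2$, where $\zeta$ is a local holomorphic frame of $\mathcal{L}$. The symbol $\Vol(M)$ refers to $g$. \emph{All other lengths, volumes and derivatives refer to the rescaled metric $dg$.} Let $\rho$ be the corresponding distance on $\X$, and let $B(x,a)=\{y\in M\mid\rho(x,y)<a\}$.

Since $M$ is totally geodesic, for $x\in M$ and $a$ fixed, normal coordinates identify $B(x,a)$ with $B_a$ when $d$ is large. We trivialize the real part of $\mathcal{E}\otimes\mathcal{L}^d$ over this ball by radial parallel transport of an orthonormal frame, and call the result the \emph{chart at $x$}. In these charts, the metric and the connection converge smoothly to the flat ones, uniformly in $x$.

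We compute the $L^2$-inner product with $\pi^{-n}$ times the rescaled volume, which does not affect $Z_d$. The covariance of $s$ is the restriction to $M\times M$ of the Bergman kernel $K_d$. We need two facts about it. First, by~\cite[Theorem~1]{MM15}, there exists $c_0>0$ such that for all $l\geq0$ and $x,y\in\X$:
\begin{equation}\label{eq decay}
|\nabla^lK_d(x,y)|\leq C_l\exp(-6c_0\rho(x,y)).
\end{equation}
Second, by~\cite[Theorem~4.2.1]{MM07} (see~\cite{Let} for the real setting), in the chart at $x\in M$:
\begin{equation}\label{eq limit}
K_d(u,v)\xrightarrow[d\to+\infty]{}\exp\left(-\tfrac12|u-v|^2\right)\mathrm{Id}_{\R^r},
\end{equation}
with all derivatives, on compact sets and uniformly in $x$. Thus $s$ converges in distribution, in $\mathcal{C}^1_{\mathrm{loc}}$ and uniformly in $x$, to the centered Gaussian field $f:\R^n\to\R^r$ with this covariance. We call $f$ the \emph{Bargmann--Fock field}.

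Let $(y_j)_{1\leq j\leq J}$ be a maximal $\frac12$-separated subset of $M$, so that $J$ is of order $N$. We set $\mathcal{B}_j=B(y_j,1)$ and fix a partition of unity $(\zeta_j)$, with $\zeta_j\in\mathcal{C}^\infty_c(\mathcal{B}_j)$ and uniformly bounded derivatives of each order. We also fix a maximal $1$-separated subset $\mathcal{Z}$ of $\X$ and a Borel partition of $\X$ into \emph{cells} $(Q_z)_{z\in\mathcal{Z}}$, with $Q_z$ within distance $1$ of $z$. Volumes grow polynomially, so for each $c>0$ the sums $\sum_je^{-c\rho(x,y_j)}$ and $\sum_ze^{-c\rho(x,z)}$ are bounded uniformly in $x\in\X$ and $d$.

\subsection{White noise and resampling}

Let $\mathbf{H}$ be the space of $L^2$-sections of $\mathcal{E}\otimes\mathcal{L}^d$ over $\X$, seen as a real Hilbert space, and let $\Pi$ be the orthogonal projection onto $\RH$. We realize $s$ as $\sum_iW(\sigma_i)\sigma_i$, where $W$ is an isonormal Gaussian process on $\mathbf{H}$ and $(\sigma_i)$ is an orthonormal basis of $\RH$. For $x\in M$, a real vector $v$ in the fiber at $x$, and $u\in\mathbf{H}$, we have:
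\begin{equation}\label{eq reproducing}
\langle s(x),v\rangle=W(K_d(\cdot,x)v)\qquad\text{and}\qquad\langle\Pi u(x),v\rangle=\langle u,K_d(\cdot,x)v\rangle.
\end{equation}
The restrictions of $W$ to the cells are independent. If $F$ is a function of $W$, let $\Delta_zF$ be its increment when the restriction to $Q_z$ is replaced by an independent copy. By~\eqref{eq decay}, \eqref{eq reproducing} and the Sobolev inequality, for fixed $a$ and $l$:
\begin{equation}\label{eq resampling}
\Norm{\Norm{\Delta_zs}_{\mathcal{C}^l(B(x,a))}}_p\leq Ce^{-c_0\rho(x,z)}.
\end{equation}
Burkholder's inequality for the martingale that reveals the cells one at a time gives:
\begin{equation}\label{eq ES}
\Norm{F-\E F}_p^2\leq C\sum_{z\in\mathcal{Z}}\Norm{\Delta_zF}_p^2.
\end{equation}

\subsection{Transversality and local topology}

For a map or section $\phi$, we set $|\phi|_1(y)=|\phi(y)|+\Norm{\nabla_y\phi}$ and
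\begin{equation*}
D(\phi,y)=|\phi(y)|+\min_{|v|=1}|\langle v,\nabla_y\phi\rangle|.
\end{equation*}
Then $\phi$ is regular if and only if $D(\phi,\cdot)>0$, and $|D(\phi+\psi,y)-D(\phi,y)|\leq|\psi|_1(y)$.

We use Thom's Isotopy Lemma in the following form. If every $\phi+t\psi$ with $t\in[0,1]$ is regular and $|\psi|/D(\phi+t\psi,\cdot)\leq\alpha$, then $Z(\phi)$ is carried onto $Z(\phi+\psi)$ by a diffeomorphism that moves points by at most $\alpha$ and fixes those outside the support of $\psi$. It is obtained by integrating the vector field of least norm that follows the zeros. If the restrictions of these maps to the boundary of a ball are regular too, there is also such a diffeomorphism preserving the ball.

For $\phi$ defined near a closed ball $\overline B$, let $\delta(\phi,B)$ be the smaller of the minimum of $D(\phi,\cdot)$ on $\overline B$ and the minimum of $D(\phi_{|\partial B},\cdot)$. Let $\kappa(\phi,B)$ be the sum of all the Betti numbers of $Z(\phi)\cap\overline B$ and of $Z(\phi)\cap\partial B$.

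\begin{lem}\label{lem local}
Let $\phi:B_2\to\R^r$ be a smooth centered Gaussian field on a Euclidean ball of dimension $\ell\geq2$. Assume that the covariance of $(\phi(y),\nabla_y\phi)$ is bounded below, and that $\E\Norm{\phi}_{\mathcal{C}^l}$ is bounded for each $l$. Then $\P(\delta(\phi,B_1)\leq t)\leq C\sqrt t$ for all $t>0$, and $\Norm{\kappa(\phi,B_1)}_p\leq C$ for each $p$. The constants depend on $\phi$ only through these bounds.
\end{lem}

\begin{proof}
Let $t<1$ and $\epsilon=\frac{1}{2(\ell+r)}$. Outside an event of probability $O(\sqrt t)$ we have $\Norm{\phi}_{\mathcal{C}^2}\leq t^{-\epsilon}$. If moreover $D(\phi,\cdot)\leq t$ somewhere in $\overline B_1$, then $(\phi(y),\langle v,\nabla_y\phi\rangle)$ has norm $O(t^{1-\epsilon})$ at some point $(y,v)$ of a fixed $t$-net of $\overline B_1\times\S^{r-1}$. The net has $O(t^{1-\ell-r})$ points and this vector has a bounded density in $\R^{\ell+r}$. A union bound gives $O(\sqrt t)$. The sphere is treated in the same way.

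For the second claim we use polynomial approximation, as in~\cite{Yom,LS}. Write $\delta=\delta(\phi,B_1)$. By Jackson's Theorem~\cite{BBL}, there is a polynomial map of degree $\nu\leq C(1+\Norm{\phi}_{\mathcal{C}^{l+1}}/\delta)^{1/l}$ whose difference with $\phi$ satisfies $|\cdot|_1\leq\delta/2$ on $\overline B_1$. It has the same $\kappa$ as $\phi$ by the Isotopy Lemma. The Milnor--Thom bound~\cite{Mil} gives $\kappa\leq C\nu^{\ell+1}$. We conclude by taking $l$ large in terms of $p$.
\end{proof}

Lemma~\ref{lem local} applies to $f$, and to $s$ in any chart, with uniform constants. It also applies to $(1-\theta)s+\theta s'$, if $s'$ is obtained by resampling any set of cells and $\theta$ is a deterministic function with bounded derivatives. Indeed, write $s=\phi_0+\phi_1$ and $s'=\phi_0+\phi_1'$, with $\phi_0,\phi_1,\phi_1'$ independent. For any linear form $\mu$ on $1$-jets,
\begin{equation*}
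\Var\mu((1-\theta)\phi_1)+\Var\mu(\theta\phi_1')\geq\tfrac12\Var\mu(\phi_1).
\end{equation*}
Hence the covariance of the $1$-jet of $(1-\theta)s+\theta s'$ is at least half that of $s$.

\begin{lem}\label{lem interpolation}
Let $z\in\mathcal{Z}$. Order the points $y_j$ in any deterministic way, and let $s^j=s+(\zeta_1+\dots+\zeta_j)\Delta_zs$. There exist random variables $T_j\geq0$ such that $\Norm{T_j}_p\leq Ce^{-c\rho(z,y_j)}$ and, almost surely:
\begin{enumerate}
\item the Betti numbers of $Z(s^j)$ and $Z(s^{j-1})$ differ by at most $T_j$;
\item the same holds for the sum of $\omega(\Sigma)$ over the components $\Sigma$, for any $[0,1]$-valued function $\omega$ that is $1$-Lipschitz for the Hausdorff distance;
\item if $T_j<1$, some diffeomorphism from $Z(s^{j-1})$ to $Z(s^j)$ moves points by at most $T_j$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $C_1$ be a large constant and set
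\begin{equation*}
\alpha_j=\min\left(1,\frac{C_1\Norm{\Delta_zs}_{\mathcal{C}^1(\mathcal{B}_j)}}{\delta(s^{j-1},\mathcal{B}_j)}\right),\qquad T_j=\alpha_j\big(1+\kappa(s^{j-1},\mathcal{B}_j)+\kappa(s^j,\mathcal{B}_j)\big).
\end{equation*}
Distinguishing whether $\delta(s^{j-1},\mathcal{B}_j)\leq e^{-c_0\rho(z,y_j)/2}$ or not, the moment bound follows from~\eqref{eq resampling}, Lemma~\ref{lem local} and H\"older's inequality.

If $\alpha_j<1$, the Isotopy Lemma gives a diffeomorphism moving points by at most $\alpha_j$, and only in $\mathcal{B}_j$. At most $\kappa(s^{j-1},\mathcal{B}_j)$ components meet this ball, so the three claims hold. If $\alpha_j=1$, we use that the two zero sets agree outside $\mathcal{B}_j$. The components avoiding $\overline{\mathcal{B}}_j$ are the same, which gives the second claim. By the Mayer--Vietoris sequence, $|b_i(Z(\phi))-b_i(Z(\phi)\setminus\mathcal{B}_j)|\leq\kappa(\phi,\mathcal{B}_j)$ for $\phi\in\{s^{j-1},s^j\}$, which gives the first.
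\end{proof}

Summing over $j$ and using~\eqref{eq ES}, we obtain for $0\leq i\leq m$:
\begin{equation}\label{eq variance upper}
\Var(b_i(Z_d))\leq C\sum_z\Big(\sum_je^{-c\rho(z,y_j)}\Big)^2\leq CN.
\end{equation}

\subsection{Moments of quasi-local sums}

\begin{dfn}
A \emph{quasi-local sum} is a random variable $S=\sum_{j=1}^JF_j$, depending on $d$, whose terms are functions of $W$ satisfying $\Norm{F_j}_p\leq C_p$ and $\Norm{\Delta_zF_j}_p\leq C_pe^{-c_p\rho(z,y_j)}$ for every $p$.
\end{dfn}

\begin{lem}\label{lem moments}
Let $S$ be a quasi-local sum. Then $|\Cov(F_j,F_{j'})|\leq Ce^{-c\rho(y_j,y_{j'})}$, and for all $\epsilon,A>0$ we have $\P(|S-\E S|>\epsilon N)=O(N^{-A})$. Moreover,
\begin{equation*}
\E\exp\left(\mathrm{i}\,\frac{S-\E S}{\sqrt N}\right)-\exp\left(-\frac{\Var S}{2N}\right)\xrightarrow[d\to+\infty]{}0.
\end{equation*}
\end{lem}

\begin{proof}
Let $F_j^T$ be the conditional expectation of $F_j$ given the cells with $\rho(z,y_j)\leq T$. By telescoping, $\lVert F_j-F_j^T\rVert_p\leq Ce^{-cT}$. Taking $T=\frac13\rho(y_j,y_{j'})$ gives the covariance bound. By~\eqref{eq ES} we have $\Norm{S-\E S}_p=O(\sqrt N)$ for all $p$, which gives the second claim.

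For the last one, we follow the cluster decomposition of~\cite[Section~3]{AL}. Fix an integer $p\geq3$ and let $T$ be a large multiple of $\ln N$. Replacing $F_j$ by $F_j^T-\E F_j$ changes the central moments of $S$ of order at most $p$ by $o(1)$. We expand $\E S^p$ as a sum over $p$-tuples of indices. In each tuple, we join two entries if their points are within distance $2T$. The expectation factorizes over the resulting clusters, and it vanishes if one of them is a singleton. There are $O(N^lT^{np})$ tuples with $l$ clusters, so those with $l<\frac p2$ contribute $o(N^{p/2})$. In the remaining tuples all the clusters are pairs. By the same count, each partition into pairs contributes $(\Var S)^{p/2}+o(N^{p/2})$. Hence, along any subsequence on which $N^{-1}\Var S$ converges, the moments of $N^{-1/2}(S-\E S)$ converge to those of a Gaussian variable.
\end{proof}

\subsection{The Bargmann--Fock field}

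By Lemma~\ref{lem local} and the Borel--Cantelli Lemma, almost surely:
\begin{equation}\label{eq tempered}
\inf_{y\in\R^n}e^{c_0|y|}D(f,y)>0.
\end{equation}
Let $\G$ be the linear span of the maps $y\mapsto e^{-|y-u|^2/2}v$, with $u\in\R^n$ and $v\in\R^r$. It is contained in the Cameron--Martin space of $f$, so $f+h$ and $f$ have equivalent distributions for all $h\in\G$.

\begin{lem}\label{lem density}
There is a countable set $\G_0\subset\G$ such that, for all $\psi\in\mathcal{C}^\infty_c(\R^n,\R^r)$ and $\epsilon>0$, some $h\in\G_0$ satisfies $|h-\psi|_1(y)\leq\epsilon e^{-2c_0|y|}$ for all $y\in\R^n$.
\end{lem}

\begin{proof}
We may assume that $r=1$. Consider the separable Banach space of $\mathcal{C}^1$ functions $\phi$ such that $e^{2c_0|y|}|\phi|_1(y)\to0$ at infinity. A continuous linear form $\tau$ on this space is given by measures of at most exponential growth, acting on $\phi$ and on its first derivatives. Hence $u\mapsto\tau(e^{\langle u,y\rangle-|y|^2/2})$ is entire on $\mathbb{C}^n$. If $\tau$ vanishes on $\G$, this function vanishes on $\R^n$, hence on $\mathrm{i}\R^n$. Then the tempered distribution $e^{-|y|^2/2}\tau$ has zero Fourier transform, so $\tau(\psi)=0$. By the Hahn--Banach Theorem, $\psi$ is in the closure of $\G$. Take for $\G_0$ a countable dense subset of $\G$.
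\end{proof}

In particular, the distribution of $f$ has full support in $\mathcal{C}^1(\overline B_1,\R^r)$.

\section{Decay of the characteristic function}\label{sec main}

This section contains the proof of Theorem~\ref{thm main}. We may assume that $\Lambda_I\neq\{0\}$. We fix finitely many non-empty models $Z(e+\psi_i)$ whose invariants $\lambda_i$ generate $\Lambda_I$, and we call the indices $i$ \emph{types}.

\subsection{Sites and bumps}

Let $\Norm{\cdot}_x$ denote the norm of $\mathcal{C}^1(\overline B_1)$ in the chart at $x$. We fix $\delta_0\in(0,\frac14)$ such that any map within $3\delta_0$ of $e+\psi_i$ in $\mathcal{C}^1(\overline B_1)$ is regular, with zero set diffeomorphic to $Z(e+\psi_i)$. By~\eqref{eq tempered} and the support property, there exist $\eta,p_0>0$ such that
\begin{equation}\label{eq p0}
\P\left(\Norm{f-e}_{\mathcal{C}^1(\overline B_1)}<\delta_0\ \text{ and }\ \forall y\in\R^n,\ D(f,y)>3\eta e^{-c_0|y|}\right)\geq5p_0.
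\end{equation}
Let $K_0$ be a uniform bound for $\sum_je^{-c_0\rho(y,y_j)}$. We fix $\epsilon>0$ such that $K_0\epsilon\leq\eta$ and $(1+2K_0)\epsilon\leq\delta_0$.

\begin{lem}\label{lem bumps}
There exists $L\geq3$ such that the following holds for $d$ large. For any $x\in M$ and any type $i$, there is $u\in\mathbf{H}$, supported in $\{\rho(x,\cdot)<L/2\}$, with $c\leq\Norm{u}\leq C$ and such that:
\begin{equation*}
\Norm{\Pi u-\psi_i}_x\leq\epsilon\qquad\text{and}\qquad\forall y\in M\setminus B(x,1),\quad|\Pi u|_1(y)\leq\epsilon e^{-2c_0\rho(x,y)}.
\end{equation*}
\end{lem}

\begin{proof}
Let $h=\sum_le^{-|\cdot-w_l|^2/2}v_l$ be given by Lemma~\ref{lem density} for $\psi_i$ and $\epsilon/4$. Reading $w_l$ and $v_l$ in the chart at $x$, we define the real holomorphic section $\tilde h=\sum_lK_d(\cdot,w_l)v_l$, and we set $u=\mathbf{1}_{\{\rho(x,\cdot)<L/2\}}\tilde h$. Since $\Pi\tilde h=\tilde h$, Equations~\eqref{eq decay} and~\eqref{eq reproducing} give
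\begin{equation*}
|\Pi u|_1(y)\leq Ce^{-3c_0\rho(x,y)}\qquad\text{and}\qquad|\Pi u-\tilde h|_1(y)\leq Ce^{-3c_0L},
\end{equation*}
with $C$ independent of $L$. The first bound gives the result outside a ball $B(x,R_0)$, where $R_0$ does not depend on $L$. On this ball $\tilde h$ converges to $h$ by~\eqref{eq limit}, so the second bound gives the result for $L$ large and then $d$ large. Finally, $\Norm{u}\leq C$ by~\eqref{eq decay}, and $\Norm{u}\geq c\sup|\Pi u|\geq c(1-\epsilon)$ because $\psi_i$ takes the value $-e$.
\end{proof}

Let $\mathcal{S}$ be a maximal $L$-separated subset of $\{y_j\}$. Its elements are called \emph{sites}. We assign a type $i(x)$ to each site, so that each type has at least $cN$ sites. Let $u_x$ be given by Lemma~\ref{lem bumps} and let $h_x=\Pi u_x$. Set $\tau_x(y)=\eta e^{-c_0\rho(x,y)}$. For any non-empty $G\subset\mathcal{S}$, our choice of $\epsilon$ ensures that:
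\begin{align}
\sum_{x\in G}|h_x|_1(y)&\leq\max_{x\in G}\tau_x(y)&&\text{for all }y\notin\bigcup_{x\in G}B(x,1),\label{eq tails}\\
\Norm{h_x-\psi_{i(x)}}_x+\sum_{x'\in\mathcal{S}\setminus\{x\}}\Norm{h_{x'}}_x&\leq\delta_0&&\text{for all }x\in\mathcal{S}.\label{eq near}
\end{align}

The $u_x$ have disjoint supports. Hence the Gaussian variables $\xi_x=W(u_x)/\Norm{u_x}^2$ are independent, and they are independent of $s^\perp=s-\sum_x\xi_xh_x$. Let $(a_x)_{x\in\mathcal{S}}$ be independent uniform variables in $\{0,1\}$, independent of $W$. We set $U_x=\xi_x-a_x$ and denote by $\mathcal{F}$ the $\sigma$-field generated by $s^\perp$ and the $U_x$. Then
\begin{equation*}
s=\Big(s^\perp+\sum_{x\in\mathcal{S}}U_xh_x\Big)+\sum_{x\in\mathcal{S}}a_xh_x,
\end{equation*}
and the first term is $\mathcal{F}$-measurable. Given $\mathcal{F}$, the $a_x$ are independent and, denoting by $g_x$ the density of $\xi_x$:
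\begin{equation}\label{eq bernoulli}
\P(a_x=1\mid\mathcal{F})=\frac{g_x(U_x+1)}{g_x(U_x)+g_x(U_x+1)}.
\end{equation}

\subsection{Counting the good sites}

Fix $K$ such that $\P(|\xi_x|>K)\leq p_0$ for all sites and all large $d$.

\begin{dfn}[Good sites]
A site $x$ is \emph{good} if $a_x=0$ and
\begin{equation}\label{eq good}
|\xi_x|\leq K,\qquad\Norm{s-e}_x\leq\delta_0,\qquad\forall y\in M,\ D(s,y)>2\tau_x(y).
\end{equation}
\end{dfn}

Here and below, we use the cut-off function $w(t)=\min(1,\max(0,2-t))$.

\begin{lem}\label{lem good}
There exists $c>0$ such that, for all $A>0$, with probability $1-O(N^{-A})$ each type has at least $cN$ good sites.
\end{lem}

\begin{proof}
Let $D_j=\min_{\overline{\mathcal{B}}_j}D(s,\cdot)$ and $t_{x,j}=2e^{c_0}\tau_x(y_j)$, so that $2\tau_x\leq t_{x,j}$ on $\mathcal{B}_j$. By Lemma~\ref{lem local}, we can fix $R$ so large that
\begin{equation*}
Y'_x=\sum_{j\,:\,\rho(x,y_j)\geq R-1}w(D_j/t_{x,j})
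\end{equation*}
has expectation at most $p_0$. Restricting the conditions in~\eqref{eq p0} to $\overline B_R$ defines an open subset of $\mathcal{C}^1(\overline B_R)$. Let $\Psi$ be a $[0,1]$-valued Lipschitz function vanishing outside this set, with $\E\Psi(f)\geq4p_0$. Reading $s$ in the chart at $x$, we set
\begin{equation*}
Y_x=\Psi(s)-\mathbf{1}_{\{|\xi_x|>K\}}-Y'_x.
\end{equation*}
For $d$ large, we have $\E Y_x\geq p_0$, and $Y_x$ is at most the indicator of~\eqref{eq good}.

The sum of the $Y_x$ over the sites of one type is quasi-local. For the first term of $Y_x$ this follows from~\eqref{eq resampling}, and the second one depends only on cells within distance $L$ of $x$. For the third one, we have:
\begin{equation*}
\Norm{\Delta_zw(D_j/t_{x,j})}_p\leq C\min\left(t_{x,j}^{\frac1{2p}},\ t_{x,j}^{-1}e^{-c_0\rho(z,y_j)}\right)\leq Ce^{-c\rho(x,y_j)-c\rho(z,y_j)},
\end{equation*}
where we took a geometric mean with a small weight on the second bound. Summing over $j$ gives the required estimate.

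By Lemma~\ref{lem moments}, with probability $1-O(N^{-A})$, at least $cN$ sites of each type satisfy~\eqref{eq good}. Since the $a_x$ are independent of $W$, we conclude by Hoeffding's inequality.
\end{proof}

\subsection{A stopping rule}

For $G\subset\mathcal{S}$, let $s_G=s-\sum_{x\in G}a_xh_x$. This section is determined by $\mathcal{F}$ and $(a_x)_{x\notin G}$. We say that $x\in G$ is \emph{flagged} for $G$ if one of the following holds:
\begin{enumerate}
\item $\Norm{s_G-e}_x>2\delta_0$;
\item there exists $y\notin\bigcup_{x'\in G}B(x',1)$ such that $D(s_G,y)\leq\tau_x(y)=\max_{x'\in G}\tau_{x'}(y)$.
\end{enumerate}
We start from $G=\mathcal{S}$. As long as some site is flagged, we remove from $G$ the first such site $x$, in a fixed order, and we reveal $a_x$. From now on $G$ denotes the final set, and $\mathcal{F}'$ denotes the $\sigma$-field generated by $\mathcal{F}$, $G$ and the revealed variables.

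\begin{prop}\label{prop exact}
Given $\mathcal{F}'$, the variables $(a_x)_{x\in G}$ are independent, with distribution~\eqref{eq bernoulli}. The set $G$ contains all the good sites. Almost surely, $s_G$ is regular and
\begin{equation}\label{eq exact}
I(Z_d)=I(Z(s_G))+\sum_{x\in G}a_x\lambda_{i(x)}.
\end{equation}
\end{prop}

\begin{proof}
For any fixed $G_0\subset\mathcal{S}$, the event $\{G=G_0\}$ is determined by $\mathcal{F}$ and $(a_x)_{x\notin G_0}$. This proves the first claim.

Let $x$ be a good site and let $G'$ be any set of sites containing it. Since $a_x=0$, Equation~\eqref{eq near} gives $\Norm{s_{G'}-e}_x\leq\Norm{s-e}_x+\delta_0\leq2\delta_0$. Let $y$ be a point outside the unit balls around the sites of $G'$, at which $\tau_x(y)=\max_{x'\in G'}\tau_{x'}(y)$. By~\eqref{eq tails},
\begin{equation*}
D(s_{G'},y)\geq D(s,y)-\tau_x(y)>\tau_x(y).
\end{equation*}
Thus $x$ is never flagged, which proves the second claim.

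For the last one we may assume that $G\neq\emptyset$. Let $\phi_t=s_G+t\sum_{x\in G}a_xh_x$ for $t\in[0,1]$. No site is flagged for $G$. Hence $D(s_G,\cdot)>\max_{x\in G}\tau_x$ outside $\bigcup_{x\in G}B(x,1)$, and all the $\phi_t$ are regular there by~\eqref{eq tails}. For $x\in G$, Equation~\eqref{eq near} gives
\begin{equation*}
\Norm{\phi_t-(e+ta_x\psi_{i(x)})}_x\leq3\delta_0<1.
\end{equation*}
In particular $\phi_t$ does not vanish on $\partial B(x,1)$, and $\phi_0=s_G$ does not vanish in $B(x,1)$. The parts of the $Z(\phi_t)$ lying outside the balls therefore form an isotopy of closed manifolds, starting from $Z(s_G)$. Inside $B(x,1)$, the zero set of $\phi_1=s$ is empty if $a_x=0$, and it is diffeomorphic to $Z(e+\psi_{i(x)})$ if $a_x=1$. The additivity of $I$ yields~\eqref{eq exact}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm main}}

Let $N_i$ be the number of $x\in G$ of type $i$ such that $|U_x|\leq K$. It is $\mathcal{F}'$-measurable, and it is at least the number of good sites of type $i$. For these sites, the probability~\eqref{eq bernoulli} is bounded away from $0$ and $1$. For $q\in[0,1]$ and $\vartheta\in\R$, we have $|1-q+qe^{\mathrm{i}\vartheta}|^2=1-q(1-q)|e^{\mathrm{i}\vartheta}-1|^2$. Hence Proposition~\ref{prop exact} gives:
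\begin{equation*}
\left|\E\left[e^{\mathrm{i}\langle t,I(Z_d)\rangle}\,\middle|\,\mathcal{F}'\right]\right|\leq\exp\Big(-c\sum_iN_i\big|e^{\mathrm{i}\langle t,\lambda_i\rangle}-1\big|^2\Big).
\end{equation*}
Let $(\mu_l)$ be a basis of the group $\Lambda_I$. Its vectors are linearly independent over $\R$, and they are integer combinations of the $\lambda_i$. Therefore
\begin{equation*}
\dist(t,\Lambda_I^*)\leq C\sum_l\dist(\langle t,\mu_l\rangle,2\pi\Z)\leq C\sum_i\big|e^{\mathrm{i}\langle t,\lambda_i\rangle}-1\big|.
\end{equation*}
We conclude by taking expectations and applying Lemma~\ref{lem good}.\qed

\section{Gaussian fluctuations}\label{sec clt}

In this section we assume that $m\geq2$ or $n=2$, and we prove the following.

\begin{prop}\label{prop clt}
The ratio $\Var(b_0(Z_d))/(N\Vol(M))$ converges to a constant depending only on $(n,r)$. If $X$ is a fixed linear combination of $b_0(Z_d)$ and $\chi(Z_d)$, then
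\begin{equation*}
\E\exp\left(\mathrm{i}\,\frac{X-\E X}{\sqrt N}\right)-\exp\left(-\frac{\Var X}{2N}\right)\xrightarrow[d\to+\infty]{}0.
\end{equation*}
\end{prop}

As in~\cite{BMM}, the point is that the effect of a local resampling on $b_0$ can be read locally. On a closed manifold, we deduce this from a uniqueness property of the scaling limit.

\subsection{Uniqueness of the unbounded component}

\begin{prop}\label{prop uniqueness}
Almost surely, $Z(f)$ has at most one unbounded component.
\end{prop}

For $r=1$, and in particular for $n=2$, this is a theorem of Severo~\cite{Sev}. We give a proof for $m\geq2$ and any $r$. Like Severo's, it combines Cameron--Martin shifts with the argument of Burton and Keane~\cite{BK}.

\begin{lem}\label{lem tubes}
Let $m\geq2$, let $B\subset\R^n$ be an open ball, and let $\phi:\R^n\to\R^r$ be a smooth map such that $\phi$ and $\phi_{|\partial B}$ are regular. There exists $\psi\in\mathcal{C}^\infty_c(B,\R^r)$ such that $\phi+\psi$ is regular and $Z(\phi+\psi)\cap\overline B$ has at most one component.
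\end{lem}

\begin{proof}
It is enough to decrease the number of components of $Z(\phi)\cap\overline B$ when there are several. Choose an embedded arc $\alpha:[-1,1]\to B$ joining two of them, not tangent to $Z(\phi)$ at its ends, and otherwise disjoint from $Z(\phi)$. The path $\phi(\alpha(t))/(1-t^2)$ is smooth and does not vanish. Multiplying $\phi$ by a $GL_r^+(\R)$-valued map, equal to the identity outside a compact subset of $B$, we can thus assume that $\phi(\alpha(t))=\pm(1-t^2)e$. By symmetry, we take the sign to be $+$.

Write $\phi=(\phi_1,\phi')$, with $\phi'$ valued in $\R^{r-1}$. The map $\phi'$ vanishes on the arc and is a submersion near its ends. Among the linear maps from the normal space of the arc to $\R^{r-1}$, the non-surjective ones have codimension at least $m+1$. So we can perturb $\phi'$ near the interior of the arc, where $\phi_1>0$, in such a way that it still vanishes on the arc and is a submersion along it. So far, the zero set has not changed.

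Near the arc, $Y=\{\phi'=0\}$ is now a manifold of dimension $m+1$, in which $Z(\phi)$ is the regular zero set of $\phi_1$. By lowering $\phi_1$ in a thin neighborhood of the arc, we attach a $1$-handle to $Y\cap\{\phi_1\leq0\}$. This replaces the two components by their connected sum, which is connected because $m\geq2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop uniqueness} for $m\geq2$]
By ergodicity, the number $\nu$ of unbounded components is almost surely constant. Assume that $\nu\geq2$, and choose a ball $B$ that meets $\min(\nu,3)$ of them with positive probability. On this event, let $\psi$ be given by Lemma~\ref{lem tubes} for $f$. The map $f+\psi$ still satisfies~\eqref{eq tempered}. By Lemma~\ref{lem density} and the Isotopy Lemma, there exist $h\in\G_0$ and a diffeomorphism from $Z(f+\psi)$ to $Z(f+h)$ preserving $\overline B$. Since $\G_0$ is countable, one deterministic $h$ works with positive probability. Recall that $f+h$ and $f$ have equivalent distributions.

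If $\nu$ is finite, $Z(f+\psi)$ has fewer than $\nu$ unbounded components, which is a contradiction. If $\nu$ is infinite, we deduce that with positive probability $B$ is a \emph{trifurcation}: the set $Z(f)\cap\overline B$ is connected, and at least three unbounded components of $Z(f)\setminus B$ meet $\partial B$.

Place of the order of $R^n$ translates of $B$ in $B_R$, with disjoint closures. Consider the finite graph whose vertices are the trifurcations among them, the components of $Z(f)\cap\partial B_R$, and the components of what remains of $Z(f)\cap\overline B_R$ after removing these trifurcations. Two vertices are adjacent if the corresponding closed sets meet. Take a minimal forest realizing all the connections between components of $Z(f)\cap\partial B_R$. Its leaves are such components. Each trifurcation separates three of them, so it has degree at least $3$ in the forest. Hence there are at most $b_0(Z(f)\cap\partial B_R)$ trifurcations. By Lemma~\ref{lem local}, applied in charts of the sphere, this quantity has expectation $O(R^{n-1})$. This contradicts stationarity for $R$ large.
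\end{proof}

\subsection{Contribution of the large components}

For $R\geq2$, we write $b_0(Z(\phi))=S_R(\phi)+L_R(\phi)$, where $S_R(\phi)$ is the sum of $w(\diam(\Sigma)/R)$ over the components $\Sigma$ of $Z(\phi)$.

\begin{lem}\label{lem large}
We have $\displaystyle\lim_{R\to+\infty}\limsup_{d\to+\infty}N^{-1}\Var(L_R(s))=0$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem interpolation}, $\Norm{\Delta_zL_R(s)}_4\leq Ce^{-c\rho(z,M)}$, uniformly in $R$. For each $a$, there are $O(N)$ cells within distance $a$ of $M$. By~\eqref{eq ES}, it is thus enough to prove that $\Delta_zL_R(s)\to0$ in probability, uniformly in $z$, as $d\to+\infty$ and then $R\to+\infty$.

Let $\epsilon\in(0,1)$, let $x$ be a point of $M$ closest to $z$, and let $s'=s+\Delta_zs$. We apply Lemma~\ref{lem interpolation}, listing first the $j_0$ points $y_j$ that belong to $B(x,a)$. The section $s''=s^{j_0}$ agrees with $s$ outside $B(x,a+1)$. For $j>j_0$ we have $\rho(z,y_j)\geq\frac12\rho(x,y_j)\geq\frac a2$. Hence we can fix $a$ such that $\sum_{j>j_0}T_j<\epsilon$ with probability at least $1-\epsilon$. On this event, $|L_R(s')-L_R(s'')|<\epsilon$, and a diffeomorphism from $Z(s'')$ to $Z(s')$ moves points by less than $1$.

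For $b>a+2$, let $\mathcal{U}$ be the set of maps $\phi\in\mathcal{C}^1(\overline B_b)$ that are regular on $\overline B_b$, on $\partial B_{a+2}$ and on $\partial B_b$, and such that at most one component of $Z(\phi)\cap\overline B_b$ meets both spheres. This set is open by the Isotopy Lemma. Since $Z(f)\cap\overline B_{a+2}$ has finitely many components, Proposition~\ref{prop uniqueness} shows that $\P(f\in\mathcal{U})>1-\epsilon$ for $b$ large. Fix such a $b$. For $d$ large, both $s$ and $s'$ belong to $\mathcal{U}$ in the chart at $x$, with probability at least $1-2\epsilon$.

Assume that all these events occur. Call a component \emph{long} if it meets $\overline B(x,a+1)$ and is not contained in $B(x,b+1)$. Each of $Z(s)$ and $Z(s'')$ has at most one long component. A point outside $B(x,b+1)$ lies on a long component if and only if it is joined to $\partial B(x,a+1)$ by a path in $Z(s)\setminus B(x,a+1)=Z(s'')\setminus B(x,a+1)$. So either there are no long components, or there is one in each zero set and their Hausdorff distance is at most $2(b+1)$. The components avoiding $\overline B(x,a+1)$ are common to both sets. Those contained in $B(x,b+1)$ do not contribute to $L_R$ if $R\geq2(b+1)$. Therefore $|\Delta_zL_R(s)|\leq\epsilon+4(b+1)/R$ with probability at least $1-3\epsilon$.
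\end{proof}

\subsection{Proof of Proposition~\ref{prop clt}}

\subparagraph*{Small components.}
Fix $R$. We have $S_R(s)=\int_MF_x\,\mathrm{d}x$, where
\begin{equation*}
F_x=\sum_{\Sigma}w\left(\frac{\diam\Sigma}{R}\right)\frac{w(\rho(x,\Sigma))}{\int_Mw(\rho(y,\Sigma))\,\mathrm{d}y},
\end{equation*}
the sum being over the components of $Z_d$. The summand is bounded and Lipschitz for the Hausdorff distance, with constants depending on $R$. It vanishes unless $\Sigma\subset B(x,2R+2)$. Hence $F_x$ has bounded moments by Lemma~\ref{lem local}. In Lemma~\ref{lem interpolation}, only the steps with $\rho(x,y_j)\leq2R+4$ can change $F_x$, so that $\Norm{\Delta_zF_x}_p\leq Ce^{-c\rho(x,z)}$. Thus $S_R(s)=\sum_j\int\zeta_j(x)F_x\,\mathrm{d}x$ is a quasi-local sum.

Let $F^\infty_u$, for $u\in\R^n$, be defined in the same way from $f$ and the Euclidean metric. By the Isotopy Lemma, this functional is continuous at every regular map, for the $\mathcal{C}^1_{\mathrm{loc}}$ convergence of the map and of the metric. By~\eqref{eq limit} and the moment bounds, $\Cov(F_x,F_u)\to\Cov(F_0^\infty,F_u^\infty)$ uniformly in $x$, where $u$ is read in the chart at $x$. These covariances decay exponentially, as in Lemma~\ref{lem moments}. The rescaled volume of $M$ is $N\Vol(M)$, so by dominated convergence:
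\begin{equation*}
\frac{\Var(S_R(s))}{N\Vol(M)}\xrightarrow[d\to+\infty]{}\sigma_R^2=\int_{\R^n}\Cov(F^\infty_0,F^\infty_u)\,\mathrm{d}u.
\end{equation*}
By Lemma~\ref{lem large} and the triangle inequality in $L^2$, the numbers $\sigma_R$ converge to some $\sigma\geq0$ as $R\to+\infty$, and $\Var(b_0(Z_d))/(N\Vol(M))\to\sigma^2$.

\subparagraph*{Euler characteristic.}
Let $\tilde s$ be an independent copy of $s$ and let $\phi_j=\tilde s+(\zeta_1+\dots+\zeta_j)(s-\tilde s)$. Since $\phi_j$ and $\phi_{j-1}$ agree outside $\mathcal{B}_j$, the additivity of $\chi$ gives:
\begin{equation*}
\chi(Z_d)-\E\chi(Z_d)=\sum_{j=1}^J\E\left[\chi\big(Z(\phi_j)\cap\overline{\mathcal{B}}_j\big)-\chi\big(Z(\phi_{j-1})\cap\overline{\mathcal{B}}_j\big)\,\middle|\,s\right].
\end{equation*}
The terms have bounded moments by Lemma~\ref{lem local}. For $\phi\in\{\phi_{j-1},\phi_j\}$, resampling $Q_z$ can change $\chi(Z(\phi)\cap\overline{\mathcal{B}}_j)$ only if $\delta(\phi,\mathcal{B}_j)\leq C\Norm{\Delta_zs}_{\mathcal{C}^1(\mathcal{B}_j)}$. This has probability at most $Ce^{-c\rho(z,y_j)}$. Hence this sum is quasi-local too.

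\subparagraph*{Conclusion.}
Replacing $b_0(Z_d)$ by $S_R(s)$ in $X$ yields, up to a constant, a quasi-local sum, to which Lemma~\ref{lem moments} applies. By Lemma~\ref{lem large}, the resulting change in $N^{-1/2}(X-\E X)$ tends to $0$ in $L^2$ as $d\to+\infty$ and then $R\to+\infty$.\qed

\section{Proof of the corollaries of Theorem~\ref{thm main}}\label{sec corollaries}

\subsection{Fourier inversion}

\begin{prop}\label{prop inversion}
Let $I$ be an additive invariant with values in $\Z^k$, and let $\Gamma\subset\Lambda_I$ be a subgroup of finite index $\iota$ in $\Z^k$. Assume that $I(Z_d)$ lies almost surely in a deterministic coset $\Gamma_d$ of $\Gamma$, and that $Y_d=N^{-\frac12}(I(Z_d)-\E I(Z_d))$ is bounded in $L^2$. Then the covariance matrix of $Y_d$ is bounded below, and $\max_b\P(I(Z_d)=b)$ is of order $N^{-\frac k2}$. If $Y_d$ converges in distribution along a subsequence, the limit has a smooth density $\gamma$ and, along this subsequence, uniformly in $b\in\Gamma_d$:
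\begin{equation*}
N^{\frac k2}\P(I(Z_d)=b)=\iota\,\gamma\left(\frac{b-\E I(Z_d)}{\sqrt N}\right)+o(1).
\end{equation*}
\end{prop}

\begin{proof}
Let $\Omega$ be the Voronoi cell of $0$ in the lattice $\Gamma^*$, whose volume is $(2\pi)^k/\iota$. Let $\varphi_d$ be the characteristic function of $Y_d$. Since $\Lambda_I^*\subset\Gamma^*$, Theorem~\ref{thm main} gives:
\begin{equation}\label{eq domination}
\forall t\in\sqrt N\,\Omega,\qquad|\varphi_d(t)|\leq e^{-c|t|^2}+O(N^{-k}).
\end{equation}
We also have $|\varphi_d(t)|\geq1-\frac12\Var\langle t,Y_d\rangle$. Taking $|t|=1$ gives the lower bound on the covariance. For $b\in\Gamma_d$ and $y=N^{-\frac12}(b-\E I(Z_d))$, Fourier inversion on $\Gamma$ reads:
\begin{equation*}
N^{\frac k2}\P(I(Z_d)=b)=\frac{\iota}{(2\pi)^k}\int_{\sqrt N\,\Omega}\varphi_d(t)e^{-\mathrm{i}\langle t,y\rangle}\,\mathrm{d}t.
\end{equation*}
By~\eqref{eq domination}, the right-hand side is bounded. The matching lower bound for the largest atom follows from Chebyshev's inequality.

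If $\varphi_d\to\varphi$ along a subsequence, then $|\varphi(t)|\leq e^{-c|t|^2}$, so the limit has a smooth density $\gamma$. The error term of~\eqref{eq domination} has integral $O(N^{-k/2})$ over $\sqrt N\,\Omega$. Hence $\varphi_d\mathbf{1}_{\sqrt N\Omega}\to\varphi$ in $L^1(\R^k)$, which proves the last claim.
\end{proof}

\subsection{Proof of Theorems~\ref{thm b0}, \ref{thm joint} and~\ref{thm betti}}

\begin{exa}\label{ex models}
Every closed connected hypersurface $\Sigma\subset\R^{m+1}$ is diffeomorphic to a model. Indeed, $\Sigma$ is the zero set of a regular function $\phi$ equal to $1$ outside a compact set. On $\R^n=\R^{m+1}\times\R^{r-1}$, consider the map
\begin{equation*}
(u,v)\longmapsto\big(1+\theta_1(v)(\phi(u)-1),\ \theta_2(u,v)\,v\big),
\end{equation*}
where $\theta_1$ and $\theta_2$ are smooth and compactly supported, $\theta_1(0)=1$, and $\theta_2=1$ near the support of $\theta_1(v)(\phi(u)-1)$. This map is regular, it equals $e$ outside a compact set, and its zero set is $\Sigma\times\{0\}$. It remains to rescale it.
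\end{exa}

In particular, $\S^m$ and the products $\S^i\times\S^{m-i}$ with $1\leq i\leq\frac m2$ are models.

\begin{proof}[Proof of Theorem~\ref{thm betti}]
Let $I=(b_i)_{0\leq i\leq m/2}$ and let $(\mathbf{e}_i)_{0\leq i\leq m/2}$ be the canonical basis of $\Z^k$. We have $I(\S^m)=\mathbf{e}_0$. The vector $I(\S^i\times\S^{m-i})$ equals $\mathbf{e}_0+\mathbf{e}_i$ if $1\leq i<\frac m2$, and $\mathbf{e}_0+2\mathbf{e}_i$ if $i=\frac m2$. Hence $\Lambda\subset\Lambda_I$. By~\eqref{eq variance upper}, Proposition~\ref{prop inversion} applies with $\Gamma=\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm b0} and~\ref{thm joint}]
For Theorem~\ref{thm b0} we take $I=b_0$ and $\Gamma=\Z$. For Theorem~\ref{thm joint} we take $I=(b_0,\chi)$ and $\Gamma=\Z\times2\Z$, which is generated by $I(\S^m)=(1,2)$ and $I(\S^1\times\S^{m-1})=(1,0)$. In both cases, by~\eqref{eq variance upper} and Proposition~\ref{prop inversion}, the covariance matrix of $Y_d$ is bounded above and below. In particular, the constant $\sigma$ obtained in the proof of Proposition~\ref{prop clt} is positive.

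From any subsequence of degrees, we can extract one along which this matrix converges to some positive definite $V$. By Proposition~\ref{prop clt}, $Y_d$ then converges to the Gaussian distribution of density $\gamma_V$. Proposition~\ref{prop inversion} gives the stated asymptotics along this subsequence, since $\gamma_V$ depends continuously on $V$ in the uniform norm. Hence they hold along the full sequence.
\end{proof}

\subsection{Proof of Corollary~\ref{cor congruences}}

In the first case, let $I$ be the vector of Betti numbers and $\Gamma=\Lambda$. In the second one, let $I$ count the components diffeomorphic to $\Sigma_1,\dots,\Sigma_l$ and let $\Gamma=\Z^l$. In both cases $\Gamma\subset\Lambda_I$, by Example~\ref{ex models}. Each non-trivial character of the finite group $\Gamma/q\Gamma$ has the form $\lambda\mapsto e^{\mathrm{i}\langle t,\lambda\rangle}$, with $t\notin\Gamma^*$ independent of $d$. By Theorem~\ref{thm main}, the corresponding Fourier coefficient of the distribution of $I(Z_d)$ is $O(d^{-A})$. Fourier inversion on $\Gamma/q\Gamma$ concludes the proof.\qed

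\end{document}
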